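\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{[\![#1]\!]}

\begin{document}
\title[Failure of Damping around Waves]{On the failure of damping in the nonlinear Boussinesq equations around traveling waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the full nonlinear 2D Boussinesq equations with viscosity and without thermal diffusion near the traveling waves $\theta=g\sin(x-ty)$, $0<g\ll1$. We prove that echo chains can grow until they are comparable to the wave itself, and that they then prevent damping of the velocity. For a dense set of perturbations in the Gevrey $3$ class of radius $cg^{1/3}$, the vertical velocity is at least $cg$ at all large times, and the energy of the perturbation grows at least like $\exp(c(gt)^{1/3})$. For generic perturbations the same holds along a sequence of times. We also show that generic finite energy perturbations of Couette flow are damped at no rate, in every Gevrey class of order larger than $6$.
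\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

This article concerns the long-time behavior of a viscous, buoyant fluid whose temperature does not diffuse:
\begin{equation}\label{eq:bous}
\begin{split}
\p_tv+v\cdot\nabla v+\nabla P&=\nu\Delta v+\theta e_2,\\
\p_t\theta+v\cdot\nabla\theta&=0,\qquad \nabla\cdot v=0,\qquad (x,y)\in\T\times\R .
\end{split}
\end{equation}
The viscosity $\nu>0$ is arbitrary and fixed. The Couette flow $v=(y,0)$, $\theta=0$ is stationary. Its shear mixes the temperature, and in the linearized problem this makes the velocity perturbation decay. The nonlinearity can undo the mixing. The resulting bursts of velocity are called \emph{echoes}, and each echo can trigger a later one.

Theorems on nonlinear damping use Gevrey regularity to keep such chains small. This is the case for Landau damping \cite{MV} and for inviscid damping \cite{BM}. For \eqref{eq:bous}, Masmoudi, Said-Houari and Zhao \cite{MSZ} treated small, localized perturbations in Gevrey classes of order less than $3$. They proved that the vertical velocity decays like $t^{-4}$.

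Nonlinear echo chains were constructed by Bedrossian \cite{Bed} for the Vlasov--Poisson equations and by Deng and Masmoudi \cite{DM} for the Euler equations. Recently Zhao and Zi \cite{ZZ} included collisions. Luo \cite{Luo} constructed a Vlasov--Poisson solution at the Gevrey $3$ threshold whose profile diverges in $H^{1000}$ while the electric field still decays. In these constructions the instability is measured in norms of high order. Non-damping is known through other mechanisms: rough steady states \cite{LZ}, and confinement of vorticity in the whole plane \cite{GL}.

The work closest to ours is Zillinger's \cite{Z}, which continues \cite{DZ,ZL}. It treats a simplified linearization of \eqref{eq:bous} around traveling waves. It identifies Gevrey $3$ as the critical class, and it constructs critical data for which the temperature blows up in Sobolev norms while the velocity converges. That paper asks what happens in the critical class for the nonlinear problem, and whether damping survives the instability there. We show that for generic data it does not.

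\subsection{Traveling Waves}
Write $v=(y,0)+u$ and $\omega=\p_xu_2-\p_yu_1$. A bar denotes the average in $x$, and $\nabla^\perp=(-\p_y,\p_x)$. Then \eqref{eq:bous} becomes
\begin{equation}\label{eq:vort}
\begin{gathered}
\p_t\omega+v\cdot\nabla\omega=\nu\Delta\omega+\p_x\theta,\qquad \p_t\theta+v\cdot\nabla\theta=0,\\
u=(\bar u_1,0)+\nabla^\perp\Delta^{-1}(\omega-\bar\omega),\qquad
\p_t\bar u_1+\p_y\overline{u_1u_2}=\nu\p_y^2\bar u_1 .
\end{gathered}
\end{equation}
\emph{All solutions in this article start with $u(0)=0$.} Only the temperature is perturbed. The initial temperature $g\sin x$ gives the traveling wave of \cite{Z},
\[
\theta_\star=g\sin(x-ty),\quad \omega_\star=f(t)\cos(x-ty),\quad
u_\star=\frac{f(t)}{1+t^2}\sin(x-ty)\binom t1 ,
\]
where $f'=-\nu(1+t^2)f+g$ and $f(0)=0$. Thus $|f|\lesssim g(1+t)^{-2}$ and $|u_\star|\lesssim g(1+t)^{-3}$. The wave is damped, and as $g\to0$ it tends to Couette flow in all local norms.

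\subsection{Main Results}
Let $\cG^s_\lambda$ be the space of real functions with finite norm
\[
\|\varphi\|_{\cG^s_\lambda}^2=\sum_k\int e^{2\lambda(|k|+|\eta|)^s}|\hat\varphi(k,\eta)|^2\,d\eta .
\]
The Gevrey $3$ class corresponds to $s=1/3$.

\begin{theorem}[Failure of damping]\label{thm:main}
For every $\nu>0$ there are $g_0,c>0$ such that the following holds for $0<g\le g_0$ and $0<\lambda\le cg^{1/3}$. Given $\varphi\in\cG^{1/3}_\lambda$, consider the solution of \eqref{eq:vort} with $\theta(0)=g\sin x+\varphi$, and the inequalities
\begin{equation}\label{eq:main}
\|u_2(t)\|_{L^\infty}\ge cg,\qquad \|u(t)-u_\star(t)\|_{L^2}\ge\exp\big(c(gt)^{1/3}\big).
\end{equation}
\begin{itemize}
\item For a dense set of $\varphi$, they hold for all sufficiently large $t$.
\item For a residual set of $\varphi$, they hold along a sequence $t_j\to\infty$.
\end{itemize}
\end{theorem}

\begin{theorem}[Finite energy perturbations of Couette flow]\label{thm:couette}
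Let $\nu,\lambda>0$ and $0<s<1/6$. There is $c>0$ such that for every $\delta\in(0,1]$ and every sufficiently large $T$ there is a compactly supported $\theta(0)$ with
\[
\|\theta(0)\|_{\cG^s_\lambda}\le\delta,\qquad \|u_2(T)\|_{L^2}\ge c\delta .
\]
Moreover, for every positive function $\zeta(t)\to0$, the data for which
\[
\limsup_{t\to\infty}\|u_2(t)\|_{L^2}/\zeta(t)=\infty
\]
form a residual subset of $\cG^s_\lambda$.
\end{theorem}

We add some remarks.
\begin{itemize}
\item Theorem \ref{thm:main} concerns the velocity itself, without derivatives. Its lower bound $cg$ is independent of the size of $\varphi$ and is comparable to the largest velocity that the wave ever attains.
\item The perturbation can be taken arbitrarily small in every Sobolev space and every $\cG^s_\lambda$ with $s<1/3$. Since $g$ is arbitrarily small too, Couette flow is not asymptotically stable in the uniformly local versions of these spaces.
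\item The scale $g^{1/3}$ of the radius is that of the linear upper bounds in \cite{Z}. The terms removed there, namely the transport by the wave and the $x$-averages, are retained here. We do not prove nonlinear stability of the waves for $\lambda\gg g^{1/3}$.
\item The wave has infinite energy, and successive echoes take place at different heights. For finite energy data we exclude every rate of decay, but not decay itself. The data in Theorem \ref{thm:couette} are spread over a long interval and are not small in the weighted $L^1$ norm used in \cite{MSZ}. The restriction $s<1/6$ comes from our localization argument.
\end{itemize}

The idea of the proof is as follows; this paragraph is only heuristic. A temperature mode $e^{ik(x-ty)+inTy}$ is resonant at time $nT/k$. Through the wave it then excites the mode $k-1$, with a gain of about $gnT/k^3$. We want the chain with $n=1$ to end at time $T$ in an echo comparable to $g$. The preceding echo, at time $T/2$, must then move the fluid by a fixed fraction of the wavelength $1/T$ of the wave. It is therefore a nonlinear event and creates all harmonics $n$. Harmonic $n$ meets about $n$ further resonances before time $T$, each with a gain of about $gT/n^2$. This growth far exceeds the decay of the harmonics in $n$.

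We avoid it by prescribing the \emph{end} of each strongly amplifying chain. Read backward in time, every large gain becomes a small factor. This gives an a priori estimate for a boundary value problem in time, and the Brouwer degree then provides the initial data.

Imposing final conditions on unstable directions is the classical idea of Lyapunov and Perron. Our norms are related to the gliding norms of \cite{MV}, with a solution-dependent radius as in \cite{LO}. Infinitely many chains are also superposed in \cite{DZ,Z,Luo}, where they are separated in frequency. We separate them in space.

\subsection{Outline of the Article}
\begin{itemize}
\item Section \ref{sec:local} shows that distant parts of a solution hardly interact.
\item Section \ref{sec:bvp} states Theorem \ref{thm:echo} on a single echo in a periodic setting and formulates the boundary value problem.
\item Section \ref{sec:echo} proves that theorem, treating the time regimes in turn.
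\item Section \ref{sec:super} localizes and superposes echoes, and proves the main results.
\end{itemize}

\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\nu$, unless stated otherwise, and $a\approx b$ if also $b\lesssim a$. A \emph{unit strip} is a set $\T\times(y_0,y_0+1)$. For $p=(k,n)\in\Z^2$ we put $|p|=|k|+|n|$ and $\jp p=1+|p|$, and we let $e=(1,0)$. Lengths of all other vectors are Euclidean. The symbol $*$ is convolution on $\Z^2$.

\section{Global Bounds and Locality}\label{sec:local}

We work with smooth solutions whose derivatives are all bounded on bounded time intervals. In the coordinates $(x-ty,y)$, local existence in this class is standard, as is continuation while $\nabla u$ is bounded. See \cite{Chae} for the global theory without shear. We need a bound that is polynomial in time and assumes no decay in $y$.

\begin{lemma}\label{lem:global}
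Let $b=\|\theta(0)\|_{L^\infty}$. The solution is global, and for $S\ge1$ and even $r\ge4$,
\[
\sup_{t\le S}\|\nabla u(t)\|_{L^\infty}\le C_{r,\nu}\,(1+bS^{1/2+1/r})^3 .
\]
\end{lemma}

\begin{proof}
Constants may depend on $r$. Work on a compact interval of existence contained in $[0,S]$, and let $\mu$ be the supremum of $|u_2|$ there. Put $R=S(1+\mu)$, $\varpi=1/\cosh((y-y_0)/R)$ and $I=\int\varpi\omega^r$. Integrate $\p_x\theta$ by parts and absorb the derivative by the viscosity. Since $|\theta|\le b$,
\[
I'\lesssim S^{-1}I+b^2R^{2/r}I^{1-2/r},\qquad I(0)=0 .
\]
Hence the $L^r$ norm of $\omega$ on every unit strip is $\lesssim H(1+\mu)^{1/r}$, where $H=bS^{1/2+1/r}$. The Biot--Savart kernel for nonzero $x$-frequencies decays exponentially in $y$, so $|u-\bar u|$ obeys the same bound. In particular $\mu\lesssim H(1+\mu)^{1/r}$, and all these quantities are $\lesssim(1+H)^{4/3}$.

Pass to the frame moving horizontally with speed $y_0+\bar u_1(t,y_0)$. Since $\p_y\bar u_1=-\bar\omega$, the velocity in this frame is $\lesssim(1+H)^{4/3}$ for $|y-y_0|\le2$. There $(\p_t-\nu\Delta)\omega$ is the divergence of a field of size $(1+H)^{8/3}$ in $L^\infty_tL^r$. Interior estimates for the heat equation bound $\omega$ in $L^\infty_tC^{1/4}$ by a multiple of this size. Schauder estimates then bound $\nabla u$.
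\end{proof}

The next lemma measures differences in $H^{-1}$, as is customary in uniqueness proofs for \eqref{eq:bous} (compare \cite{DP}). It needs no bound on $\nabla\theta$.

\begin{lemma}\label{lem:local}
Let two solutions satisfy $\|\theta^i\|_{L^\infty}+\|\nabla u^i\|_{L^\infty}\le\Lambda$ on $[0,S]$, where $\Lambda\ge1$. Let $\varpi=1/\cosh((y-y_0)/2)$. Then for $t\le S$,
\[
\|\varpi(u^1-u^2)(t)\|_{L^2}\lesssim e^{C\Lambda^2t}\|\varpi(\theta^1-\theta^2)(0)\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Denote differences by $\delta$, and set
\[
E=\|\varpi\delta\theta\|_{H^{-1}}^2+\|\varpi\delta\omega\|_{H^{-1}}^2+\|\varpi\delta\bar u_1\|_{L^2}^2 .
\]
Let $\Delta\psi=\delta\omega-\delta\bar\omega$ with $\bar\psi=0$. Testing with $\varpi^2\psi$ gives
\[
\|\nabla(\varpi\psi)\|_{L^2}^2-\|\varpi'\psi\|_{L^2}^2=-\int\varpi^2\psi\,\delta\omega .
\]
By $|\varpi'|\le\varpi/2$ and Poincar\'e's inequality in $x$, it follows that $\|\varpi\delta u\|_{L^2}^2\lesssim E$. The differences solve
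\begin{gather*}
(\p_t+v^1\cdot\nabla)\delta\theta=-\nabla\cdot(\theta^2\delta u),\qquad
(\p_t-\nu\p_y^2)\delta\bar u_1=-\p_y\delta\,\overline{(u_1-\bar u_1)u_2},\\
(\p_t+v^1\cdot\nabla-\nu\Delta)\delta\omega=\p_x\delta\theta-\nabla\cdot(\omega^2\delta u).
\end{gather*}
For $\phi=(1-\Delta)^{-1}F$, integration by parts gives
\[
\Big|\int\phi\,v^1\cdot\nabla F\Big|\lesssim\Lambda\|\nabla\phi\|_{L^2}^2\le\Lambda\|F\|_{H^{-1}}^2 .
\]
The commutator of the transport with $\varpi$ is multiplication by $u_2^1\varpi'/\varpi$, which is $O(\Lambda)$ in $W^{1,\infty}$. The terms containing $\theta^2\delta u$ and $\omega^2\delta u$ contribute $O(\Lambda E)$. The remaining terms, including the commutators of $\Delta$ with $\varpi$, are bounded by
\[
C\Lambda E^{1/2}\big(\|\varpi\delta\omega\|_{L^2}+\|\varpi\p_y\delta\bar u_1\|_{L^2}\big)+CE .
\]
The viscosity controls the squares of the two norms in parentheses. Thus $E'\lesssim\Lambda^2E$.
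\end{proof}

In particular solutions are unique, and local $L^2$ norms of $u(t)$ depend continuously on the data. Summing over $y_0\in\Z$ shows that $u-u_\star$ stays in $L^2$ in Theorem \ref{thm:main}. We will also use that
\begin{equation}\label{eq:gal}
(u,\theta)(t,x,y)\mapsto(u,\theta)(t,x-y_0t,y-y_0)
\end{equation}
maps solutions to solutions and fixes the traveling wave.

\section{A Boundary Value Problem for the Echo Chains}\label{sec:bvp}

Both main results rest on the following theorem.

\begin{theorem}[A single echo]\label{thm:echo}
There are $g_0,T_*,c_0>0$, depending only on $\nu$, with the following property. Let $0<g\le g_0$, $T\ge T_*$ and $gT\ge T^{1/3}$. Then there is a real function
\[
\varphi_T=\sum_{p=(k,n)}a_p\,e^{ikx+inT(y+\beta_0\sin x)},\qquad |\beta_0|\le1,\qquad\sum_pe^{|p|}|a_p|\le g,
\]
with $p$ restricted to $1\le|n|\le|k|\le T$ and $|k|\ge c_0(g|n|T)^{1/3}$, such that the solution with $\theta(0)=g\sin x+\varphi_T$ satisfies the following. For all $t\in[T-1,T]$, the $L^2$ norm of $u_2(t)$ on every unit strip is at least $c_0g$.
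\end{theorem}

We first choose $M$ large and set $\Gamma=M^2$. We then choose $\eps$ small depending on $M$, set $g_0=\eps^4$, and finally choose $T_*$ large. \emph{Implicit constants do not depend on $M,\eps,g,T$.} Define
\[
\tau=\sqrt T,\qquad N=\lfloor\sqrt{gT/M}\rfloor,\qquad K=\lfloor N/\sqrt\eps\rfloor .
\]
Then
\begin{equation}\label{eq:par}
T^{1/7}\le N\le K\le\eps\tau,\qquad MN^2\le gT\le4MN^2,\qquad gT/K^2\lesssim M\eps .
\end{equation}
The time regimes are separated by
\[
T_1=\tau,\qquad T_2=T/2-\tau,\qquad T_3=T-\tau .
\]

\subsection{The Equations}
We look for solutions that are functions of $(z,w)=(x-ty,Ty)\in\T^2$, with a periodic stream function. The equation for $\bar u_1$ then follows from the one for $\omega$. The gradient becomes $D=(\p_z,T\p_w-t\p_z)$. On $e^{i(kz+nw)}$ it has the symbol $ip_t$, where
\[
p_t=(k,nT-kt),\qquad |n|T(1+t^2)^{-1/2}\le|p_t|\lesssim T|p|\quad(t\le T).
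\]
Write $\theta=\theta_\star+\vt$, $\omega=\omega_\star+\Omega$ and $u=u_\star+V$, where $V=D^\perp\Psi$ and $\Omega=D\cdot D\Psi$. The mode $p=0$ always vanishes, and $|p_t|\ge1$ for all other modes. With $|u|_q:=|u_{\star,q}|+|V_q|$, the Fourier coefficients satisfy
\begin{align}
\p_t\vt_p&=R_p+\cT_p,\label{eq:theta}\\
\p_t\Omega_p+\nu|p_t|^2\Omega_p&=ik\vt_p+F_p,\label{eq:omega}
\end{align}
where
\begin{gather*}
R_p=\frac{igTn}2(\Psi_{p+e}+\Psi_{p-e}),\qquad
\cT_p=-i\sum_q(u_q\cdot p_t)\vt_{p-q},\\
|F_p|\le2|p_t|^2(|u|*|V|)_p .
\end{gather*}
Here $F$ is the curl of the divergence of a quadratic expression in the velocities. Note that $T|n||\Psi_p|=|V_p\cdot e_t|\le2t|V_p|$ for $t\ge1$. The divergence form of the transport equation also gives
\begin{equation}\label{eq:Q}
|\p_t\vt_p|\le|p_t|Q_p,\qquad Q:=|V|*|\theta_\star|+|u|*|\vt| .
\end{equation}
For $s\le t$ let $E_p(t,s)=\exp(-\nu\int_s^t|p_{s'}|^2ds')$. Both $|p_t|/|p_s|$ and its inverse are at most $1+t-s$. Moreover, for each fixed $j$,
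\begin{equation}\label{eq:E}
(1+t-s)^jE_p^{1/2}\le C_j,\qquad
\int_{-\infty}^t|p_s|^2E_p^{1/2}ds+\int_s^\infty|p_t|^2E_p^{1/2}dt\lesssim1 .
\end{equation}

At early times the transport by the wave changes $w$ by about $gT$, which is not small. On $[0,T_1]$ we therefore use the Lagrangian coordinate
\[
w=T\big(y+\beta(t)\sin z\big),\qquad \beta(t)=\int_t^{T_1}\frac{f(s)}{1+s^2}\,ds=O\big(g(1+t)^{-3}\big).
\]
It agrees with $Ty$ at $t=T_1$, and the map $(x,y)\mapsto(z,w/T)$ preserves area. In these coordinates $\nabla=\mathsf SD$, where
\[
\mathsf S=\mathrm{Id}+\beta(t)\cos z\binom1{-t}\begin{pmatrix}t&1\end{pmatrix},
\]
and the divergence of a field $G$ is $D\cdot(\mathsf S^{\mathsf T}G)$. The entries of $\mathsf A=\mathsf S^{\mathsf T}\mathsf S-\mathrm{Id}$ are trigonometric polynomials in $z$ of degree two and size $O(g)$. Equation \eqref{eq:theta} holds with $u$ replaced by $D^\perp\Psi$. The other equations are
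\begin{equation}\label{eq:lag}
\begin{gathered}
D\cdot(\mathrm{Id}+\mathsf A)D\Psi=\Omega,\qquad (\p_t-\nu D\cdot D)\Omega=D\cdot H,\\
H=\nu\mathsf AD\Omega+\mathsf S^{\mathsf T}\big(\vt e_1-(\omega_\star+\Omega)(\mathsf SD\Psi)^\perp\big).
\end{gathered}
\end{equation}

Until the end of Section \ref{sec:degree}, both systems are projected onto the modes $|p|\le N_\infty$, where $N_\infty>4K$ is arbitrary. No estimate depends on $N_\infty$. The projected equations are polynomial ordinary differential equations. Their solutions are global, because $\|\theta\|_{L^2}$ is conserved and the cubic term cancels in the $L^2$ estimate for $\Omega$.

\subsection{The Boundary Conditions}
All functions are real. Each class of modes below is described for $n\ge1$ and is understood to contain the negatives of its elements. Let $t_p=nT/k$ be the resonant time, and let $A_p=gt_p/k^2$ be the expected gain.

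\begin{defi}\label{def:modes}
A mode is \emph{active} if $n<k\le K$. For $n\le2N$ put
\[
k_n=\max\big(n,\lceil n^2/N\rceil-1\big),\qquad K_n=\lfloor5(N^2n)^{1/3}\rfloor,
\]
so that $k_n<2n<K_n\le7N$.
\begin{itemize}
\item The \emph{chain modes} are those with $n\le2N$ and $k_n<k\le K_n$.
\item The \emph{terminal modes} are $(k_n,n)$ for $n\le2N$.
\item The \emph{pinned modes} are the active modes with $k>2n$ that are not chain modes.
\item All other active modes are \emph{free}.
\item The \emph{seed modes} are the pinned modes and $(K_n,n)$ for $n\le2N$.
\end{itemize}
\end{defi}

The definition and \eqref{eq:par} give
\begin{equation}\label{eq:classes}
\begin{aligned}
&A_p\ge M/125,\quad n^2/k\le N&&\text{for chain modes},\\
&n^2/k\le N+1&&\text{for terminal modes},\\
&n^2/k\ge N+\tfrac14,\quad N<k\le2n&&\text{for free modes},\\
&k\ge2(N^2n)^{1/3},\quad k>2n&&\text{for seed modes}.
\end{aligned}
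\end{equation}
For the second and third lines, note that $n^2/k-n^2/(k+1)\in[\frac14,1]$ when $n\le k<2n$.

The \emph{window} of an active mode is $I_p=\{t:|nT-kt|\le\tau\}$. Since $K\le\eps\tau$, the following hold.
\begin{itemize}
\item We have $t\approx t_p$ on $I_p$. The window lies in $(T_1,T_2)$ if $k>2n$, and in $(T_2,T_3)$ if $k\le2n$.
\item If $p$ and $p+e$ are active, then $I_{p+e}$ ends before $I_p$ begins.
\item If $p$ is not active and $0<|k|\le K$, then $|nT-kt|\ge\tau$ on $[T_1,T_3]$.
\end{itemize}

The initial data are $\Omega(0)=0$ and $\vt_p(0)=a_p$, where $a$ is supported on the seed modes. Let $\hat t_p=\min(t_p,T_3)$. Given $\kappa\ge0$, we want to choose $a$ such that
\begin{equation}\label{eq:bc}
\begin{gathered}
\vt_{(1,1)}(T_3)=\kappa,\\
\vt_p(\hat t_p)=0\quad\text{for all other terminal modes and all pinned modes}.
\end{gathered}
\end{equation}
There are exactly as many conditions as unknowns.

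\section{Construction of the Echo}\label{sec:echo}

\subsection{The Small Time Regime}

\begin{lemma}\label{lem:small}
Let $p\mapsto\ell_p$ be even and subadditive, with $\ell_p\ge|p|$ and $\ell_e\le2$. Let $W_p=(\jp p^{50}+N\jp p^{49})e^{\ell_p}$, and suppose that $\|a\|_W:=\sum W_p|a_p|\le1$. Then
\[
\sum_p\sup_{t\le T_1}W_p(|\vt_p|+|\Omega_p|)\lesssim\|a\|_W,\qquad
\|\vt(T_1)-a\|_W\lesssim\eps\|a\|_W .
\]
\end{lemma}

\begin{proof}
Use the decreasing weights
\[
W^1_p=W_pe^{(\tau-t)|p|/T},\qquad W^0_p=\jp pe^{\ell_p+(\tau-t)|p|/T},
\]
and the norms $\|G\|_i=\sum_p\sup_{t\le t'}W^i_p|G_p|$, where $t'\le T_1$. They satisfy
\[
\|GG'\|_i\lesssim\|G\|_i\|G'\|_0+\|G\|_0\|G'\|_i .
\]
Seed modes have $N^{2/3}\le|p|\le2K$. Hence $\|a\|_1\lesssim\|a\|_W$ and $\|a\|_0\lesssim N^{-32}\le T^{-4}$. We make the bootstrap assumption $\|\vt\|_0+\|D\Omega\|_0\le T^{-3}$.

Multiplication by $\mathsf A$ has norm $O(g)$ and preserves $n$. The elliptic equation therefore gives $\|D\Psi\|_i\lesssim\||D|^{-1}\Omega\|_i$ for each harmonic $n$ separately. As $|p_t|\ge\max(1,|n|\tau/2)$,
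\[
\|D\Psi\|_i\lesssim\|D\Omega\|_i,\qquad\|\p_w\Psi\|_i\lesssim\tau^{-3}\|D\Omega\|_i .
\]
By Duhamel's formula and \eqref{eq:E},
\[
\|D\Omega\|_i\lesssim\|H\|_i\lesssim\|\vt\|_i+(g+T^{-3})\|D\Omega\|_i,
\]
so $\|D\Omega\|_i\lesssim\|\vt\|_i$.

The decay of the weights provides the damping term $\cD_i=T^{-1}\sum_p\int_0^{t'}|p|W^i_p|\vt_p|$. We have $|\cT_p|\lesssim T\sum_q|(D\Psi)_q||p-q||\vt_{p-q}|$, and thus
\begin{align*}
\sum_p\int_0^{t'}W^i_p|R_p|&\lesssim gT\tau\|\p_w\Psi\|_i\lesssim g\|\vt\|_i,\\
\sum_p\int_0^{t'}W^i_p|\cT_p|&\lesssim T^2\|D\Psi\|_0\cD_i+T\tau\|D\Psi\|_i\|\vt\|_0\lesssim T^{-1}(\cD_i+\|\vt\|_i).
\end{align*}
Integrating \eqref{eq:theta} gives $\|\vt\|_i+\cD_i\lesssim\|a\|_i$. For $i=0$ this improves the bootstrap assumption, so we may take $t'=T_1$. For $i=1$ it gives the first claim. The last two displayed bounds then give the second.
\end{proof}

\subsection{A Weight Adapted to the Solution}
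For $t\in[T_1,T_3]$ define
\begin{align*}
W_p(t)&=\big(\jp p^{50}+N\jp p^{49}1_{t<T_2}\big)e^{\ell_p(t)},\\
\ell_p(t)&=|k|+(\Gamma+1)|n|-h_n(t)+\gamma_p(t),\\
h_n(t)&=\Gamma\big(|n|t/T-N\big)_+1_{t\ge T_2},\\
\gamma_p(t)&=\frac1\eps\int_t^{T_3}d_p(s)\,ds,\qquad
d_p(t)=\sum_qe^{\ell_q(t)}\big(|u_{\star,q}\cdot p_t|+|V_q\cdot p_t|\big).
\end{align*}
The term $\gamma$ compensates for the transport. The term $h$ leaves room for the free modes to grow. The factor $N$ records that the perturbation is still very small before time $T_2$.

The last line is a finite system of ordinary differential equations for $\gamma$, to be solved backward from $T_3$. Whenever its solution exists, $\gamma_p$ is a seminorm in $p$. Also $(\Gamma+1)|n|-h_n$ is concave and increasing in $|n|$. So $\ell_p$ is even, subadditive and at least $|p|$, and $W_p$ is nonincreasing in time.

Put
\[
\rho_p(t)=t+\frac T{\min(\jp p,N)},\qquad \tn G=\sum_p\int_{T_1}^{T_3}\rho_pW_p|G_p|\,dt,
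\]
and
\[
\alpha=\frac1g\sum_pW_p(T_1)|a_p|,\qquad
Z=\frac1g\sum_p\sup_{[T_1,T_3]}W_p(|\vt_p|+|\Omega_p|),\qquad B=\tn V .
\]
Finally, let $\cN(a)=\alpha+Z+B$ if $\gamma$ exists on $[T_1,T_3]$, and $\cN(a)=\infty$ otherwise.

Let $\sigma(t)=1/N$ for $t<T_2$ and $\sigma(t)=1$ for $t\ge T_2$. Directly from the definitions,
\begin{equation}\label{eq:alg}
\begin{gathered}
W_{p+q}\lesssim W_pe^{\ell_q}+e^{\ell_p}W_q,\qquad\jp pe^{\ell_p}\le\sigma W_p,\\
\sigma T\lesssim\rho_p\le2T,\qquad T\le\jp p\rho_p .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:weight}
Suppose that $\cN\le\eps^2$. Then $\ell_e\le2$, so that $W_{p\pm e}\approx W_p$. For every interval $I\subset[T_1,T_3]$,
\begin{equation}\label{eq:glide}
\frac1\eps\int_Id_p\lesssim\frac\eps T\sup_I|p_t|,\qquad
\frac1\eps\int_{T_1}^{T_2}d_p\lesssim\frac{\eps|p|}N .
\end{equation}
In particular $W_p\approx W_p(t_p)$ on the window of an active mode. Moreover,
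\begin{equation}\label{eq:bil}
\tn Q+\tn{|u|*|V|}\lesssim g\cN .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:alg}, $T\int\sum_qe^{\ell_q}|V_q|\lesssim B$. Since $u_\star\cdot e_t=0$, this gives $\gamma_e\lesssim B/\eps\le\eps$, and hence $\ell_e\le2$. Together with $T\int_{T_1}^\infty|u_\star|\lesssim g$, it also gives the first bound in \eqref{eq:glide}.

For the second bound we use
\[
T\int_{T_1}^{T_2}\sum_qe^{\ell_q}|V_q|\le\int_{T_1}^{T_2}\sum_q\rho_q\jp qe^{\ell_q}|V_q|\le\frac BN .
\]
The wave contributes $|u_{\star,\pm e}\cdot p_t|\lesssim gT|n|t^{-4}$, whose integral is $\lesssim g|n|/\tau\le g|p|/N$.

On a window we have $|p_t|\le2\tau$, and $h_n$ varies by at most $\Gamma\tau/T$. This proves $W_p\approx W_p(t_p)$.

Finally, \eqref{eq:alg} yields
\[
\tn{|V|*|\theta_\star|}\lesssim gB,\qquad
\tn{|u_\star|*|\vt|}\lesssim g^2Z,\qquad
\tn{|V|*|\vt|}\lesssim gBZ .
\]
In the last two bounds $\vt$ may be replaced by $V$, since $|V_p|\le|\Omega_p|$.
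\end{proof}

\subsection{The Resonant Regime}
The following a priori estimate is the heart of the proof.

\begin{prop}\label{prop:apriori}
If $\cN(a)\le\eps^2$ and \eqref{eq:bc} holds, then $\cN(a)\lesssim e^\Gamma\kappa/g$.
\end{prop}

\begin{proof}
Lemma \ref{lem:small} applies with the weight $W(T_1)$. For active modes write $X_p=\vt_p(t_p)$, and let
\[
Y=\frac1g\sum_{p\text{ chain}}A_pW_p(t_p)|X_p| .
\]
We first bound $Z$ and $B$ in terms of $\alpha$ and $Y$. We then bound $Y$ and $\alpha$ by using the boundary conditions.

\medskip
\underline{The forward estimate.}
Let
\[
\cD=\sum_p\int d_pW_p|\vt_p|,\qquad \mathbf T=\sum_p\int W_p|\cT_p| .
\]
Incompressibility gives $u_q\cdot p_t=u_q\cdot(p-q)_t$. For the velocity $u_\star$ we use $W_p\approx W_{p\pm e}$, and for $V$ we use \eqref{eq:alg}. This yields
\[
\mathbf T\lesssim\cD+\int\sigma T\Big(\sum_qW_q|V_q|\Big)\Big(\sum_pW_p|\vt_p|\Big)dt\lesssim\cD+gBZ .
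\]
We also have $\sum_p\int W_p|R_p|\lesssim gB$. Since $\p_t\log W_p\le-d_p/\eps$, equation \eqref{eq:theta} implies
\[
\sum_p\sup W_p|\vt_p|+\cD/\eps\lesssim g\alpha+gB+\mathbf T .
\]
The multiple of $\cD$ in $\mathbf T$ is absorbed on the left. Next, \eqref{eq:omega} and \eqref{eq:E} give
\[
\sum_p\sup W_p|\Omega_p|\lesssim g\alpha+\sum_p\sup W_p|\vt_p|+(g+gZ)gZ .
\]
Altogether,
\begin{equation}\label{eq:Z}
Z\lesssim\alpha+B,\qquad\mathbf T\lesssim\eps g\cN .
\end{equation}

\medskip
\underline{The non-resonant part of the velocity.}
For active $p$ let
\[
\Omega^{\rm res}_p(t)=ikX_p\int_{I_p\cap[T_1,t]}E_p(t,s)\,ds,
\]
and let $\Omega^{\rm res}_p=0$ otherwise. Put $\Omega^{\rm err}=\Omega-\Omega^{\rm res}$, and split $\Psi$ and $V$ accordingly. We claim that
\begin{equation}\label{eq:err}
\tn{V^{\rm err}}\lesssim M\eps\,\cN .
\end{equation}
We have $\rho_p(t)\le(1+t-s)\rho_p(s)$ and $W_p(t)\le W_p(s)$ for $s\le t$. So \eqref{eq:E} gives
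\begin{equation}\label{eq:kernel}
\int_s^{T_3}\rho_p(t)W_p(t)\frac{E_p(t,s)}{|p_t|}\,dt\lesssim\frac{\rho_p(s)W_p(s)}{|p_s|^3}.
\end{equation}
We apply this to each term in Duhamel's formula for $\Omega^{\rm err}$.
\begin{itemize}
\item Since $|p_{T_1}|\ge\tau/2$, the data at time $T_1$ contribute $\lesssim T\tau^{-3}gZ$.
\item By \eqref{eq:bil}, the term $F$ contributes $\lesssim g\cN$.
\item For $|k|>K$ we use $\int_\R|k||p_s|^{-3}ds\lesssim K^{-2}$. The source $ik\vt_p$ then contributes $\lesssim TK^{-2}gZ\lesssim M\eps Z$.
\item For $0<|k|\le K$, the integral of $|k||p_s|^{-3}$ over $\{|nT-ks|\ge\tau\}$ is at most $1/T$. These times contribute $\lesssim gZ$.
\end{itemize}
There remains the source $ik(\vt_p(s)-X_p)$ on the window of an active mode. By \eqref{eq:Q} and Fubini's theorem, it contributes at most a constant times
\[
\int_{I_p}\rho_pW_p|p_t|Q_p(t)\int_{|s-t_p|\ge|t-t_p|}\frac{|k|}{|p_s|^3}\,ds\,dt\lesssim\int_{I_p}\rho_pW_pQ_p\,dt .
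\]
The sum over $p$ is $\lesssim g\cN$ by \eqref{eq:bil}. This proves \eqref{eq:err}.

\medskip
\underline{The resonant part of the velocity.}
By \eqref{eq:kernel},
\[
\tn{V^{\rm res}}\lesssim\sum_{p\text{ active}}\frac{\rho_p(t_p)}{k^2}W_p(t_p)|X_p| .
\]
Pinned and terminal modes contribute nothing. A chain mode has $k\le7N$ and $t_p\ge T/k$, so $\rho_p(t_p)\le8t_p$. Hence the chain modes contribute $\lesssim Y$.

Let $p$ be free, and set $s_p=\max(T_2,t_p-T/(4n))$. By \eqref{eq:classes},
\[
W_p(t_p)\le e^{-\Gamma/4}W_p(s_p-),\qquad
W_p(t_p)\le e^{-\Gamma n(t_p-t)/T}W_p(t)\quad(s_p\le t\le t_p).
\]
On this interval $|p_t|\le K+2n(t_p-t)$, and so $e^{-\Gamma n(t_p-t)/T}|p_t|\lesssim T/\Gamma$. Integrating \eqref{eq:Q} from $s_p$ to $t_p$ gives
\[
\sum_{p\text{ free}}W_p(t_p)|X_p|\lesssim e^{-\Gamma/4}gZ+\Gamma^{-1}\tn Q\lesssim g\cN/\Gamma .
\]
For free modes $\rho_p/k^2\le2T/N^2\lesssim M/g$. Since $\Gamma=M^2$, we conclude with \eqref{eq:err} that
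\begin{equation}\label{eq:B}
B\lesssim Y+\cN/M .
\end{equation}

\medskip
\underline{Reading the chains backward.}
Let $q$ be a chain mode, and let $p=q-e=(k,n)$. Then $p$ is a chain mode or a terminal mode. Put $t^*=T_2$ if $k=2n$, and $t^*=\hat t_p$ otherwise. The window $I_q$ ends before $t^*$, while $\Psi^{\rm res}_{p-e}$ vanishes up to $t^*$. Integrating \eqref{eq:theta}, we obtain
\begin{equation}\label{eq:step}
\tilde A_qX_q=\vt_p(t^*)-\vt_p(T_1)-\int_{T_1}^{t^*}\Big(\cT_p+\frac{igTn}2\big(\Psi^{\rm err}_{p+e}+\Psi^{\rm err}_{p-e}\big)\Big)dt,
\end{equation}
where
\[
\tilde A_q=\frac{gTn(k+1)}2\int_{I_q}\int_s^{t^*}\frac{E_q(t,s)}{|q_t|^2}\,dt\,ds\gtrsim A_q .
\]
For the lower bound, restrict the positive integrand to $0\le s-t_q\le1$ and $0\le t-s\le(k+1)^{-2}$. There $|q_t|^2\le5(k+1)^2$ and $E_q\ge e^{-5\nu}$.

We multiply \eqref{eq:step} by $W_q(t_q)$ and compare the weights. On $[t_q,\hat t_p]$ we have $|p_t|\lesssim T$, so $\gamma_p$ varies by $O(\eps)$ by \eqref{eq:glide}. By \eqref{eq:classes}, up to time $\hat t_p$ the function $h_n$ vanishes if $p$ is a chain mode, and is at most $\Gamma$ if $p$ is terminal. The time $T_2$ does not lie in $(t_q,t^*)$. Consequently
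\[
W_q(t_q)\lesssim W_p(T_1),\qquad W_q(t_q)\lesssim e^\Gamma W_p(t)\quad(T_1\le t<t^*).
\]
After summation over $q$, the integrals in \eqref{eq:step} thus contribute at most
\[
Ce^\Gamma\big(\mathbf T+g\tn{V^{\rm err}}\big)\lesssim e^\Gamma M\eps\,g\cN .
\]
Since $p$ is not a seed mode, Lemma \ref{lem:small} bounds the contribution of $\vt_p(T_1)$ by $C\eps g\alpha$. For $\vt_p(t^*)$ there are three cases.
\begin{itemize}
\item If $p$ is terminal, this term vanishes unless $p=(1,1)$. In that case it contributes $\lesssim e^\Gamma\kappa$.
\item If $p$ is a chain mode and $k\ne2n$, it contributes
\[
\lesssim W_p(t_p)|X_p|\lesssim M^{-1}A_pW_p(t_p)|X_p| .
\]
\item If $k=2n$, the weight jumps at $T_2$, and we only have $W_q(t_q)\lesssim(N/n)W_p(t)$ on $[T_2,t_p]$. On this interval $|p_t|\lesssim n\tau$. By \eqref{eq:Q} the contribution is
\[
\lesssim\frac NnW_p(t_p)|X_p|+N\tau\int_{T_2}^{t_p}W_pQ_p\,dt .
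\]
Here $N/n\lesssim A_p/M$, because $A_p\approx MN^2/n^2$ and $n\le2N$. The second terms sum to $\lesssim(N\tau/T)\tn Q\lesssim\eps g\cN$.
\end{itemize}
Summing, we find $Y\lesssim Y/M+e^\Gamma(\kappa/g+M\eps\cN)$. As $M$ is large,
\begin{equation}\label{eq:Y}
Y\lesssim e^\Gamma(\kappa/g+M\eps\,\cN).
\end{equation}

\medskip
\underline{The size of the seeds.}
Let $p$ be a seed mode, so that $t_p<T_2$. The mode $p+e$ is pinned or not active, so $\Psi^{\rm res}_{p+e}=0$. Also $\Psi^{\rm res}_{p-e}$ vanishes up to $t_p$. Therefore
\[
\vt_p(T_1)=X_p-\int_{T_1}^{t_p}\Big(\cT_p+\frac{igTn}2\big(\Psi^{\rm err}_{p+e}+\Psi^{\rm err}_{p-e}\big)\Big)dt .
\]
Since $|p|\le2N/\sqrt\eps$, the second bound in \eqref{eq:glide} shows that $W_p(T_1)\lesssim W_p(t)$ on $[T_1,t_p]$. Moreover $X_p=0$ unless $p$ is a chain mode. Lemma \ref{lem:small}, \eqref{eq:Z} and \eqref{eq:err} now give
\begin{equation}\label{eq:alpha}
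\alpha\lesssim Y/M+M\eps\,\cN .
\end{equation}

Combining \eqref{eq:Z}, \eqref{eq:B}, \eqref{eq:Y} and \eqref{eq:alpha}, we arrive at
\[
\cN\lesssim e^\Gamma\kappa/g+\big(M^{-1}+e^\Gamma M\eps\big)\cN .
\]
The last term is absorbed by our choice of $M$ and $\eps$.
\end{proof}

\subsection{Choice of the Initial Data}\label{sec:degree}

\begin{prop}\label{prop:exist}
There is $a$, supported on the seed modes and with $\sum e^{|p|}|a_p|\le g$, for which the solution of the unprojected equations satisfies
\[
\vt_{(1,1)}(T_3)=\eps^3g,\qquad\|\omega(T_3)\|_{L^2(\T^2)}\lesssim g .
\]
\end{prop}

\begin{proof}
Fix $N_\infty$. Let $\Phi(a)$ be the vector of the left-hand sides in \eqref{eq:bc}. Then $\Phi$ is a smooth map between real vector spaces of the same finite dimension. Write \eqref{eq:bc} as $\Phi(a)=\kappa\mathbf e$.

The set $\mathcal O=\{\cN<\eps^2\}$ contains $0$ and is bounded. It is open by continuous dependence for ordinary differential equations. By \eqref{eq:glide}, $\gamma$ is uniformly bounded for $a\in\mathcal O$. Hence $\gamma$ exists for every $a\in\overline{\mathcal O}$, the function $\cN$ is continuous there, and $\cN=\eps^2$ on $\p\mathcal O$.

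Let $0\le\kappa\le\eps^3g$. By Proposition \ref{prop:apriori}, any solution in $\overline{\mathcal O}$ has $\cN\le Ce^\Gamma\eps^3<\eps^2$. So there is no solution on $\p\mathcal O$, and the degree $\deg(\Phi,\mathcal O,\kappa\mathbf e)$ is independent of $\kappa$.

For $\kappa=0$ the only solution is $a=0$. The proofs of Lemmas \ref{lem:small} and \ref{lem:weight} and of Proposition \ref{prop:apriori} remain valid if the terms quadratic in the perturbation are deleted from the equations and $V$ is deleted from $d_p$. Then $\cN$ is homogeneous in $a$, and the proposition with $\kappa=0$ says that the derivative $\Phi'(0)$ is injective. The degree is therefore $\pm1$, and a solution with $\kappa=\eps^3g$ exists in $\mathcal O$.

Now let $N_\infty\to\infty$. The seed modes do not depend on $N_\infty$. By $\cN<\eps^2$ and Lemma \ref{lem:small},
\[
\sum_pe^{|p|}|a_p|\le g,\qquad\sum_p\sup_{t\le T_3}e^{|p|}(|\vt_p|+|\Omega_p|)\lesssim g .
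\]
The equations then bound the time derivative of each coefficient uniformly in $N_\infty$. A subsequence converges to a smooth solution of the unprojected equations with the stated properties.
\end{proof}

\subsection{The Final Time Regime}

\begin{proof}[Proof of Theorem \ref{thm:echo}]
Take $a$ from Proposition \ref{prop:exist} and $\beta_0=\beta(0)$. By \eqref{eq:par} and \eqref{eq:classes}, $\varphi_T$ has the required form. The solution is global by Lemma \ref{lem:global}. By uniqueness and \eqref{eq:gal} it remains a function on $\T^2$.

We follow it on $[T_3,T]$, using norms in $L^2(\T^2)$. Conservation of $\|\theta\|$ and the enstrophy estimate give $\|\theta\|+\|\omega\|\lesssim g$.

Split every function as $G=G^d+G^o$, where $G^d$ contains the modes with $k=n$. These are the functions of $z+w$ alone, so $u^d\cdot DG^d=0$. All other modes satisfy
\[
|p_t|\ge|n-k|\,T\,(1+(T-t)^2)^{-1/2}\ge\tau/2 .
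\]
The one-dimensional Sobolev inequality in the variable $z+w$ gives
\[
\|\omega^du^o\|\lesssim\|\omega^d\|\big(\|u^o\|+\|\p_zu^o\|\big)\lesssim g\|\omega^o\| .
\]
We test the vorticity equation with $\omega^o$. The term $u\cdot D\omega^o$ drops out, and $u^o\cdot D\omega^d$ is absorbed by the viscosity. Thus
\[
\frac d{dt}\|\omega^o\|^2+\nu\|D\omega^o\|^2\lesssim g^2,\qquad
\|\omega^o(t)\|\lesssim g\big(\tau^{-1}+e^{-\nu T(t-T_3)/8}\big).
\]
It follows that $\|u^o\|\lesssim g/\tau$ and $\int_{T_3}^T\|u^o\|\,dt\lesssim g/\tau$.

Let $p=(1,1)$, so that $|p_t|^2=1+(T-t)^2\le2\tau^2$. Only products of two off-diagonal factors contribute to the nonlinear terms at this mode. Hence
\[
|\p_t\theta_p|\lesssim\tau\|u^o\|\|\theta\|,\qquad
|\p_t\omega_p+\nu|p_t|^2\omega_p-i\theta_p|\lesssim\tau\|u^o\|\|\omega\|\lesssim g^2 .
\]
The first bound gives $\theta_p=\eps^3g+O(g^2)$ on $[T_3,T]$. For $t\in[T-1,T]$ the second then gives
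\[
\omega_p(t)=i\eps^3g\int_{T_3}^tE_p(t,s)\,ds+O\big(g^2+ge^{-\nu(\tau-1)}\big).
\]
The integral is at least $e^{-5\nu}$, and $g\le\eps^4$. So the $p$-th coefficient of $u_2(t)$ has modulus $|\omega_p|/|p_t|^2\gtrsim\eps^3g$. In the coordinates $(z,y)$ the solution has period $2\pi/T$ in $y$. Parseval's identity therefore gives the lower bound on every unit strip.
\end{proof}

\section{Infinitely Many Echoes and Failure of Damping}\label{sec:super}

Fix a Gevrey $2$ function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\chi_L(y)=\chi(y/L)$ for $L\ge1$, and let $s\le1/3$. Then $\|\chi_L\|_{\cG^s_\lambda}\le C_{s,\lambda}L^{1/2}$. Also $\chi_L\varphi\to\varphi$ in $\cG^s_\lambda$ as $L\to\infty$, so compactly supported functions are dense.

A shift of contour shows that the $l$-th Fourier coefficient of $e^{inT\beta_0\sin x}$ is bounded by $\min(1,e^{2|n|T-|l|})$. We sum separately over $|l|\le4|n|T$ and $|l|>4|n|T$, and use $|n|\le|k|\le T$. The bounds on $a$ in Theorem \ref{thm:echo} then give
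\begin{equation}\label{eq:seed}
\|\chi_L\varphi_T\|_{\cG^s_\lambda}\le C_{s,\lambda}L^{1/2}\,T\sup_{n\ge1}\exp\big(6\lambda(nT)^s-c_0(gnT)^{1/3}\big).
\end{equation}
Note also that $|\varphi_T|\le g$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lambda\le c_0g^{1/3}/12$, and let $\varphi^0\in\cG^{1/3}_\lambda$ have compact support. For large integers $j$, take $\varphi_j$ from Theorem \ref{thm:echo} with $T=j$. Set
\[
L_j=\exp\big(\tfrac{c_0}2(gj)^{1/3}\big),\qquad
\varphi=\varphi^0+\sum_{j\ge j_0}(\chi_{L_j}\varphi_j)(x,y-y_j),
\]
where the $y_j$ are chosen so that all supports are disjoint. By \eqref{eq:seed},
\[
\|\varphi-\varphi^0\|_{\cG^{1/3}_\lambda}\le C_\lambda\sum_{j\ge j_0}j\exp\big(-\tfrac{c_0}4(gj)^{1/3}\big),
\]
which tends to zero as $j_0\to\infty$.

Fix a large $j$ and use \eqref{eq:gal} to move $y_j$ to the origin. The initial temperature then agrees with $g\sin x+\varphi_j$ on $|y|\le L_j$. Both are bounded by $2g+\|\varphi^0\|_{L^\infty}$. By Lemma \ref{lem:global} with $r=4$, both solutions satisfy the hypothesis of Lemma \ref{lem:local} on $[0,j]$ with $\Lambda\le Cj^3$. Here $C$ depends on $\varphi^0$ but not on $j$. On every unit strip in $|y|\le L_j/2$, their velocities therefore differ in $L^2$ by at most
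\[
C\exp(Cj^7-L_j/4),
\]
which tends to zero as $j\to\infty$.

So for large $j$ and $t\in[j-1,j]$, the $L^2$ norm of $u_2(t)$ is at least $c_0g/2$ on each of these strips. Since $u_\star\to0$ uniformly, we obtain
\[
\|u_2(t)\|_{L^\infty}\gtrsim c_0g,\qquad\|u(t)-u_\star(t)\|_{L^2(|y-y_j|\le L_j)}\gtrsim c_0gL_j^{1/2}.
\]
For small $c$ this gives \eqref{eq:main} at all large times, which proves the first statement.

For the second, let $\mathcal U_j$ be the set of $\varphi$ for which there is $t>j$ with the following two properties:
\begin{itemize}
\item the $L^2$ norm of $u_2(t)$ on some unit strip exceeds $\sqrt{2\pi}\,cg$;
\item the $L^2$ norm of $u(t)-u_\star(t)$ on some bounded set exceeds $\exp(c(gt)^{1/3})$.
\end{itemize}
This set is open by Lemmas \ref{lem:global} and \ref{lem:local}. For small $c$ it is dense by the construction above. Every element of $\bigcap_j\mathcal U_j$ has the claimed property.
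\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:couette}]
Constants may now depend on $s$ and $\lambda$. Choose $\mu\in(0,1/6]$ with $3s<1/2-\mu$, and put
\[
g=T^{-1/2-\mu},\qquad L=c_1\delta^2g^{-2},\qquad\theta^T=\chi_L\,(g\sin x+\varphi_T).
\]
Theorem \ref{thm:echo} applies for large $T$. Since $gnT\ge(nT)^{1/2-\mu}$, the right-hand side of \eqref{eq:seed} tends to zero as $T\to\infty$. Thus $\|\theta^T\|_{\cG^s_\lambda}\le CgL^{1/2}+o(1)\le\delta$ if $c_1$ is small.

Compare the solutions with data $\theta^T$ and $g\sin x+\varphi_T$. Lemma \ref{lem:global} with $r\ge1/\mu$ gives $\Lambda\le C$ for both on $[0,T]$. We have $L=c_1\delta^2T^{1+2\mu}$. By Lemma \ref{lem:local}, their velocities differ on unit strips in $|y|\le L/2$ by at most $C\exp(CT-L/4)=o(g)$. Hence
\begin{equation}\label{eq:finite}
\|u_2(T)\|_{L^2(|y|\le L/2)}\gtrsim c_0gL^{1/2}=c_0\sqrt{c_1}\,\delta ,
\end{equation}
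which proves the first claim.

Now let $\mathcal U_j$ be the set of data for which the $L^2$ norm of $u_2(t)$ on some bounded set exceeds $j\zeta(t)$ at some time $t>j$. It is open, as before. To see that it is dense, fix a compactly supported $\theta^0$ and $\delta\in(0,1]$. Choose $T>j$ so large that the lower bound \eqref{eq:finite} exceeds $2j\zeta(T)$, and consider the data
\[
\theta^0+\theta^T(x,y-y_0).
\]
They lie within distance $\delta$ of $\theta^0$, and the bounds of Lemma \ref{lem:global} are uniform in $y_0$. After the shift \eqref{eq:gal}, Lemma \ref{lem:local} shows that the velocity at time $T$ converges locally in $L^2$, as $y_0\to\infty$, to the one generated by $\theta^T$. So these data belong to $\mathcal U_j$ for large $y_0$. Intersecting the sets $\mathcal U_j$ completes the proof.
\end{proof}

In summary, neither viscosity nor the nonlinearity stops an echo chain before it reaches the velocity field at the scale of the underlying wave. It remains open whether a small smooth perturbation of Couette flow with finite energy can fail to be damped altogether. This would require the same fluid to take part in infinitely many echoes.

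\end{document}
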